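\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Fol}{\mathcal{F}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\be}{\boldsymbol{\beta}}
\newcommand{\ga}{\boldsymbol{\gamma}}

\title{Spin structures and surface bundles without Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Floer homology is used to show that, for every $g\ge 2$, infinitely many hyperbolic three-manifolds fiber over the circle with fiber of genus $g$ and carry no Anosov flow. No orientability condition is imposed on the flow. The proof combines the non-vanishing theorem for taut foliations with a vanishing theorem for certain spin structures on large Dehn fillings. The same method gives, for each $d$, hyperbolic manifolds none of whose covers of degree at most $d$ carries an Anosov flow or a taut foliation with zero Euler class. These can be chosen either to fiber or to have any prescribed first Betti number.
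\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a closed, oriented three-manifold. The flow of a nowhere-zero vector field $X$ on $Y$ is \emph{Anosov} if it preserves a splitting $TY=\R X\oplus E^s\oplus E^u$ into line bundles, contracting $E^s$ and expanding $E^u$ exponentially. Does every hyperbolic three-manifold that fibers over the circle carry such a flow? Our main result is that the answer is no, in every genus.

\begin{theorem}\label{thm:Main}
For each $g\ge 2$, there are infinitely many closed hyperbolic three-manifolds that fiber over the circle with fiber of genus $g$ and carry no Anosov flow.
\end{theorem}

B\'eguin, Bonatti, Ma and Yu constructed Anosov flows on many fibered hyperbolic manifolds, and asked whether most, or almost all, such manifolds carry one \cite[Question 1.1]{BBMY}. The theorem shows that there are infinitely many exceptions even when the genus is fixed. It makes no assertion about a randomly chosen monodromy.

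Hyperbolic rational homology spheres without Anosov flows have been known since the work of Roberts, Shareshian and Stein \cite{RSS}; see also \cite{CD}, \cite{KMOS}, \cite{Yu}. The first examples had no taut foliation at all. When $b_1>0$ this obstruction is unavailable, by a theorem of Gabai \cite{Gabai}. The closest earlier result is due to Hedden, Raoux and Van Horn-Morris \cite{HRV}. They have announced that certain fibered hyperbolic manifolds, including zero-surgeries on hyperbolic $L$-space knots, carry no Anosov flow for which $E^s$ and $E^u$ are \emph{orientable}. The underlying Floer-theoretic obstruction was found independently by Beiner \cite{Beiner}, and it too needs orientability. Theorem~\ref{thm:Main} has no such hypothesis. As far as we know, it gives the first closed hyperbolic manifolds with $b_1>0$ that carry no Anosov flow of any kind.

To exclude non-orientable flows, we have to control the double covers of $Y$. The method in fact controls all covers up to any given degree.

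\begin{theorem}\label{thm:Covers}
Let $d\ge1$. Each of the following classes contains infinitely many closed hyperbolic three-manifolds $Y$ such that no cover of $Y$ of degree at most $d$ carries an Anosov flow, or a taut foliation with zero Euler class:
\begin{enumerate}
\item the manifolds that fiber over the circle with fiber of genus $p-1$, for any given prime $p>2d$;
\item the manifolds with first Betti number $b$, for any given $b\ge0$.
\end{enumerate}
\end{theorem}

Potrie has asked whether every closed hyperbolic three-manifold has a finite cover with an Anosov flow \cite[Question 8]{Potrie}. We do not settle this, but Theorem~\ref{thm:Covers} shows that there can be no universal bound on the degree of the cover, even for fibered manifolds. The theorem also bears on Yazdi's question of which manifolds with $b_1>0$ have a taut foliation with zero Euler class \cite{Yazdi}. Xie \cite{Xie} has found graph manifolds with large $b_1$ that have none. Boyer, Gordon, Hu and McCoy \cite{BGHM} have found rational homology spheres, some of them hyperbolic, that have taut foliations but none with zero Euler class. The idea of excluding that one Euler class by means of the Floer homology of a Dehn surgery appears in their work, for knots in $S^3$.

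Our strategy comes from the paper of Kronheimer, Mrowka, Ozsv\'ath and Szab\'o on lens space surgeries \cite{KMOS}. There, a non-vanishing theorem for taut foliations, with local coefficients, is played off against surgery relations that compare the given manifold with one whose Floer homology is trivial. We use the Heegaard Floer form of the non-vanishing theorem \cite{OSGenus}. As in work of Ni \cite{Ni}, the manifold with trivial Floer homology will be one containing a non-separating sphere. A fibered hyperbolic manifold always has non-zero Floer homology, so the comparison must be made in a single $\SpinC$ structure. For this reason we replace the surgery exact sequence by an adaptation of the large surgery argument of \cite{OSKnots}, \cite{Rasmussen}.

In outline, the proof of Theorem~\ref{thm:Main} runs as follows. On a cover of degree at most two, an Anosov flow gives a taut foliation with trivial tangent bundle. The Floer homology of that cover is then non-zero in a $\SpinC$ structure that comes from a spin structure. Now compose a fixed monodromy with high powers of the Dehn twists along $g$ curves which cut the fiber into a planar surface. The resulting mapping tori are Dehn fillings of one manifold, and the filling along the limiting slopes contains a non-separating sphere. We show that a spin structure which is of bounding type on each of the curves sees only the Floer homology of the limiting manifold, which is zero. A condition on the monodromy modulo two ensures that all spin structures are of this type, both on the mapping torus and on its double cover.

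\subsubsection*{Outline}
Section~\ref{sec:Floer} collects the properties of Floer homology that we need, and states the non-vanishing theorem and the surgery theorem. In Section~\ref{sec:Main} we deduce Theorem~\ref{thm:Main} from them. The surgery theorem is proved in Section~\ref{sec:Surgery}. Section~\ref{sec:Further} contains the proof of Theorem~\ref{thm:Covers} and an application to partially hyperbolic diffeomorphisms.

\subsubsection*{Remark on conventions}
Three-manifolds and their covers are connected and oriented, and flows are smooth. Foliations are cooriented, with smooth leaves and continuous tangent plane field. A foliation is \emph{taut} if some closed $2$-form is positive on its leaves. Euler classes are integral. We identify $H^2(M,\partial M;\Z)$ with $H_1(M;\Z)$ by Poincar\'e duality, and write $\F=\Z/2\Z$.

\section{Floer homology with local coefficients}
\label{sec:Floer}

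\subsection{The Floer groups}

Let $\Lambda$ be the Novikov field over $\F$. Its elements are the sums $\sum_{r\in\R}a_rT^r$ having only finitely many non-zero terms below any given exponent. A class $\omega\in H^2(Y;\R)$ makes $\Lambda$ into a module over $\F[H_2(Y;\Z)]$, on which $S$ acts by $T^{\omega(S)}$. For a $\SpinC$ structure $\s$, we write
\[
\HF(Y,\s;\omega)
\]
for the Heegaard Floer homology with coefficients in this module \cite[Section 8]{OSTwo}, \cite[Section 3.1]{OSGenus}.

We shall compute this group as follows. Take a pointed Heegaard diagram $(\Sigma,\al,\be,w)$ which is \emph{admissible}, meaning that every non-zero periodic domain has multiplicities of both signs. By \cite[Lemma 4.12]{OSOne}, some area form on $\Sigma$ has integral zero on all periodic domains. By adding a large multiple of it to a suitable $2$-form, we obtain an area form $\Omega$ with $\int_P\Omega=\omega([P])$ for every periodic domain $P$. The chain complex is spanned over $\Lambda$ by the generators $\x$ with $\s_w(\x)=\s$. The differential counts holomorphic disks missing $w$, each with weight $T^a$, where $a$ is the $\Omega$-area of its domain.

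\begin{defn}
A $\SpinC$ structure $\s$ on $Y$ is negligible if there is a non-zero class $S\in H_2(Y;\R)$ such that $\HF(Y,\s;\omega)=0$ whenever $\omega(S)\ne0$.
\end{defn}

Reversing the orientation of $Y$ dualizes the complex, up to the sign of $\omega$. So this notion does not depend on the orientation. The basic example is the following; see \cite[Lemma 3.3]{Ni}.

\begin{lemma}\label{lem:Sphere}
If $S\subset Z$ is an embedded sphere and $\omega(S)\neq0$, then $\HF(Z,\ft;\omega)=0$ for every $\ft$.
\end{lemma}

\begin{proof}
The sphere is non-separating, so it determines an $S^1\times S^2$ summand. By the connected sum formula, the complex has as a tensor factor the complex $\Lambda\to\Lambda$ with differential $1+T^{\omega(S)}$. This factor is acyclic.
\end{proof}

\subsection{The non-vanishing theorem}

The next result is due to Ozsv\'ath and Szab\'o \cite[Section 4]{OSGenus}. It is the counterpart of \cite[Theorem 6.1]{KMOS}.

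\begin{theorem}\label{thm:NonVanishing}
Let $\Fol$ be a taut foliation of $Y\not\cong S^1\times S^2$. Then the $\SpinC$ structure $\s_\Fol$ determined by its tangent planes is not negligible.
\end{theorem}

We recall how this form of the statement is obtained; compare \cite[Theorem 3.6]{Ni}. The classes of closed forms positive on $\Fol$ make up a non-empty open subset of $H^2(Y;\R)$. Each such class $\omega$ is represented by a symplectic form on $[-1,1]\times Y$ which weakly fills a pair of contact structures close to $T\Fol$. This is proved in \cite{ET}, and in \cite{Bowden}, \cite{KR} for foliations of our regularity. In \cite{OSGenus}, the contact class with coefficients in $\Z[\R]$, twisted by $\omega$, is sent by a $\Z[\R]$-linear cobordism map to a generating function for invariants of a closed symplectic four-manifold. An extreme coefficient of this function is $\pm1$, so the class remains non-zero over $\Lambda$. Thus $\HF(-Y,\s_\Fol;\omega)\neq0$ for an open set of $\omega$, and such a set lies in no hyperplane.

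The connection with Anosov flows is as follows.

\begin{defn}
A three-manifold is $D$-obstructed if none of its covers of degree at most $D$ has a taut foliation with zero Euler class.
\end{defn}

\begin{lemma}\label{lem:Anosov}
If $Y$ is $2d$-obstructed, then no cover of $Y$ of degree at most $d$ carries an Anosov flow.
\end{lemma}

\begin{proof}
Suppose that such a cover carries an Anosov flow. On a further cover of degree at most two, $E^s$ is trivial. So is $E^u$, because the manifold is oriented. The weak stable foliation is then cooriented, and its tangent bundle $\R X\oplus E^s$ is trivial. It has no compact leaf, since the flow would preserve such a leaf while shrinking its area. It is therefore taut \cite{Sullivan}, contrary to the hypothesis.
\end{proof}

\subsection{Spin structures}

Let $\sigma$ be a spin structure on $Y$, and write $\s_\sigma$ for the associated $\SpinC$ structure. We can represent $\sigma$ by a framing $(v,v',v'')$ of $TY$, and then $\s_\sigma$ is represented by the vector field $v$. In particular, if a foliation $\Fol$ has zero Euler class, then $T\Fol$ is trivial and $\s_\Fol=\s_\sigma$ for some $\sigma$.

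A simple closed curve $c$ on an oriented surface $F\subset Y$ is framed by $F$, so it inherits a spin structure from $\sigma$. Set $q_\sigma(c)=0$ if this is the bounding spin structure on the circle, and $q_\sigma(c)=1$ otherwise. The value depends only on the framed isotopy class of $c$. We use three standard facts \cite{Johnson}.

First, $q_\sigma$ defines a function on $H_1(F;\F)$ which is a \emph{quadratic form}: it satisfies $q(x+y)=q(x)+q(y)+x\cdot y$. Two quadratic forms differ by an element of $H^1(F;\F)$. Second, $q_\sigma(c)=0$ if $c$ bounds a compressing disk for $F$. Third, if $v$ is normal to $F$ along $c$, then $q_\sigma(c)=0$ exactly when $v'$ has odd winding number relative to the tangent of $c$.

\subsection{The surgery theorem}

Let $M$ be a compact three-manifold whose boundary consists of $k$ tori. On the $i$th torus, choose curves $\mu_i$ and $\lambda_i$ meeting once, with the sign of $\mu_i\cdot\lambda_i$ independent of $i$. For $n=(n_1,\dots,n_k)$, consider the Dehn fillings
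\[
Z=M(\mu_1,\dots,\mu_k),\qquad
Y_n=M(\lambda_1+n_1\mu_1,\dots,\lambda_k+n_k\mu_k).
\]

\begin{theorem}\label{thm:Surgery}
Suppose that $\mu_1,\dots,\mu_k$ are linearly independent in $H_1(M;\Q)$, and that $Z$ contains a non-separating sphere. Then there is an $N$ with the following property. If $n_i\ge N$ for all $i$, and if $\sigma$ is a spin structure on $Y_n$ with $q_\sigma(\mu_i)=0$ for all $i$, then $\s_\sigma$ is negligible.

Moreover, the order of $\mu_1$ in $H_1(Y_n;\Z)$ tends to infinity with $\min_i n_i$.
\end{theorem}

The proof occupies Section~\ref{sec:Surgery}. From the exact sequence of the pair $(Z,M)$, the independence hypothesis holds whenever $H_2(M;\Q)\to H_2(Z;\Q)$ is onto. Equivalently, it holds whenever the cores of the filling solid tori are rationally null-homologous in $Z$. Together with Theorem~\ref{thm:NonVanishing}, the surgery theorem gives:

\begin{cor}\label{cor:Surgery}
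In the situation of Theorem~\ref{thm:Surgery}, suppose that $n_i\ge N$ for all $i$ and that $Y_n$ is hyperbolic. If every spin structure $\sigma$ on $Y_n$ has $q_\sigma(\mu_i)=0$ for all $i$, then $Y_n$ has no taut foliation with zero Euler class. \qed
\end{cor}

\section{Proof of Theorem~\ref{thm:Main}}
\label{sec:Main}

We carry out the construction for covers of degree at most $D$, where $D\ge2$ is arbitrary. Theorem~\ref{thm:Main} needs only the case $D=2$.

\subsection{The choice of monodromy}

Let $F$ be a closed oriented surface of genus $g\ge2$. Fix disjoint curves $c_1,\dots,c_g$ with connected complement, and disjoint curves $c_1',\dots,c_g'$ completing them to a standard symplectic basis. Let $L\subset H_1(F;\Z)$ be the span of the $c_i$, and let $\tau_i$ be the right-handed Dehn twist along $c_i$. We write $Y(\phi)$ for the mapping torus of $\phi\in\Mod(F)$.

\begin{defn}\label{def:Suitable}
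A mapping class $\phi$ is $D$-suitable if:
\begin{enumerate}
\item every cover of $Y(\phi)$ of degree at most $D$ is one of the cyclic covers $Y(\phi^m)$;
\item $\phi^m-1$ is invertible on $H_1(F;\F)$ for $1\le m\le D$;
\item $\phi$ preserves a quadratic form $q$ with $q(c_i)=0$ for all $i$.
\end{enumerate}
\end{defn}

Let $G$ be the quotient of $\pi_1(F)$ by the intersection of the kernels of all homomorphisms to the symmetric group $S_D$. This is a finite characteristic quotient, and it maps onto $H_1(F;\F)$. Let $\Gamma\subset\Mod(F)$ consist of the classes that are trivial in $\mathrm{Out}(G)$ and fix every quadratic form. This is a normal subgroup of finite index.

Whether $\phi$ is $D$-suitable depends only on the coset $\Gamma\phi$. For conditions (2) and (3), this is clear. For (1), note that every homomorphism $\pi_1(Y(\phi))\to S_D$ factors through $G\rtimes_\phi\Z$. This group, with its projection to $\Z$, is determined by the image of $\phi$ in $\mathrm{Out}(G)$.

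\begin{lemma}\label{lem:Coset}
Suppose that $\phi_0$ is $D$-suitable and preserves the reduction of $L$ modulo two. Then there is a $D$-suitable pseudo-Anosov class $\phi$ with $L\cap\phi(L)=0$.
\end{lemma}

\begin{proof}
Write the restriction of $\phi_0$ to $L$ as a pair of $g\times g$ integer matrices $(P,R)$, giving its components along the $c_i$ and the $c_i'$ respectively. By hypothesis, $\det P$ is odd. Composing with the $t$th power of the Dehn twist along each $c_i'$ replaces $R$ by $R\pm tP$. Take $t$ to be a large multiple of the index of $\Gamma$. Then $\det(R\pm tP)\neq0$, and the resulting class $\phi_1$ lies in $\Gamma\phi_0$.

Choose a prime $\ell$ not dividing this determinant, and let $\Gamma'\subset\Gamma$ be the subgroup acting trivially on $H_1(F;\Z/\ell\Z)$. Every $\phi\in\Gamma'\phi_1$ is $D$-suitable and satisfies $L\cap\phi(L)=0$.

It remains to find a pseudo-Anosov class in this coset. The pairs of invariant foliations of pseudo-Anosov classes are dense among pairs of projective measured foliations. So we can choose a pseudo-Anosov class $\psi$ whose unstable foliation is not carried to its stable foliation by $\phi_1$. By \cite[Th\'eor\`eme 1]{Papadopoulos}, the class $\psi^s\phi_1$ is pseudo-Anosov for all large $s$. We take $s$ divisible by the index of $\Gamma'$ in $\Mod(F)$.
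\end{proof}

\subsection{Applying the surgery theorem}

\begin{prop}\label{prop:Twist}
Let $\phi$ be a $D$-suitable pseudo-Anosov class with $L\cap\phi(L)=0$, and put
\[
\phi_n=\tau_1^{n_1}\cdots\tau_g^{n_g}\,\phi .
\]
Then the manifolds $Y(\phi_n)$ include infinitely many distinct $D$-obstructed hyperbolic manifolds.
\end{prop}

\begin{proof}
If $\psi$ is pseudo-Anosov and $\tau$ is a Dehn twist, then $\tau^s\psi$ is pseudo-Anosov for all but finitely many $s$ \cite{LongMorton}, \cite{Fathi}. Applying this $g$ times, we find vectors $n$, with $\min n_i$ arbitrarily large, such that $\phi_n$ is pseudo-Anosov and each $n_i$ is divisible by the index of $\Gamma$. We consider only these $n$. Then $\phi_n$ lies in $\Gamma\phi$, so it is $D$-suitable, and $Y(\phi_n)$ is hyperbolic \cite{Thurston}. By condition (1), the covers that we must examine are the $Y(\phi_n^m)$ with $m\le D$.

Fix such an $m$. Place the curves $c_i$ on a fiber of $Y(\phi)$. Their preimage in $Y(\phi^m)$ is a link of $mg$ components, lying on $m$ fibers. Let $M$ be its exterior. On each boundary torus, let $\mu$ be the longitude given by the fiber, and let $\lambda$ be the meridian of the link. Then $Y(\phi_n^m)$ is obtained by filling each torus over $c_i$ along $\lambda+n_i\mu$. The signs $\mu\cdot\lambda$ are all the same, because all the twists are right-handed.

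We next identify the filling $Z$ along the curves $\mu$. Let $H$ be the handlebody in which the $c_i$ bound disks. Surgery on the curves $c_i\times\{0\}$ in $F\times[-1,1]$, with the surface framing, attaches $2$-handles along the $c_i$ to each half of the product. The result is two punctured copies of $H$, glued along a sphere. So $Z$ contains $m$ disjoint non-separating spheres. Cutting along them and capping off with balls, we obtain $m$ copies of the closed manifold $W=H\cup_\phi(-H)$. Hence
\[
Z\cong W\#\cdots\#W\#(S^1\times S^2).
\]
The group $H_1(W;\Z)=H_1(F;\Z)/(L+\phi(L))$ is finite, so $b_1(Z)=1$. It follows that $H_2(Z;\Q)$ is spanned by a fiber disjoint from the link. The hypotheses of Theorem~\ref{thm:Surgery} therefore hold for $M$.

Finally, let $\sigma$ be any spin structure on $Y(\phi_n^m)$. On each of the $m$ fibers, $q_\sigma$ is a quadratic form invariant under the return map, which lies in $\Gamma\phi^m$. The form $q$ of condition (3) is also invariant. Their difference is an invariant element of $H^1(F;\F)$, and it is zero by condition (2). Thus $q_\sigma(\mu)=0$ on every boundary torus of $M$.

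By Corollary~\ref{cor:Surgery}, the manifold $Y(\phi_n^m)$ has no taut foliation with zero Euler class once $\min n_i$ is large. There are finitely many $m$ to consider, so $Y(\phi_n)$ is then $D$-obstructed.

By condition (2), we have $b_1(Y(\phi_n))=1$, so $c_1$ is a torsion class in $Y(\phi_n)$. Its order tends to infinity, by the last part of Theorem~\ref{thm:Surgery}. So infinitely many of these manifolds are distinct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Let $B\in GL(g,\F)$ be the companion matrix of an irreducible polynomial of degree $g$. Since $g\ge2$, it does not have $1$ as an eigenvalue. Choose $\phi_0\in\Mod(F)$ acting on $H_1(F;\F)$, in the basis $c_i,c_i'$, by the symplectic matrix
\[
\begin{bmatrix}B&0\\0&(B^{t})^{-1}\end{bmatrix}.
\]
Both $\phi_0-1$ and $\phi_0^2-1=(\phi_0-1)^2$ are invertible over $\F$. In particular $H_1(Y(\phi_0);\F)=\F$, so the only double cover of $Y(\phi_0)$ is $Y(\phi_0^2)$. The quadratic form
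\[
q\Bigl(\sum x_ic_i+\sum y_ic_i'\Bigr)=\sum x_iy_i
\]
is invariant and vanishes on the $c_i$. So $\phi_0$ is $2$-suitable, and it preserves $L$ modulo two. The theorem now follows from Lemma~\ref{lem:Coset}, Proposition~\ref{prop:Twist} and Lemma~\ref{lem:Anosov}.
\end{proof}

\section{Proof of the surgery theorem}
\label{sec:Surgery}

We now prove Theorem~\ref{thm:Surgery}, in the notation used there. We shall show that, when the $n_i$ are large, the complex of $(Y_n,\s_\sigma)$ either is zero or is isomorphic to the complex of $Z$ in some $\SpinC$ structure. The winding diagrams and the small triangles are those of the large surgery theorems in \cite{OSKnots} and \cite{OSRational}. The essential step is Lemma~\ref{lem:Middle}, where the hypothesis on $\sigma$ forces all the relevant generators into the middle of every winding region.

\subsection{The Heegaard diagrams}

Choose a Heegaard splitting of $Z$, of genus $h\ge3$, in which the $\beta$-handlebody is a boundary connected sum of the $k$ filling solid tori and one further handlebody. We can then choose a diagram $(\Sigma,\al,\be,w)$ with $\beta_i=\mu_i$ for $i\le k$. The $\lambda_i$ appear as disjoint curves on $\Sigma$, with $\lambda_i$ meeting $\beta_i$ once and missing the other $\beta$-curves. After an isotopy of the $\alpha$-curves, the diagram is admissible.

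For $1\le i\le h$, let $A_i=S^1\times[-1,1]$ be a thin annulus about $\beta_i=S^1\times\{0\}$. We take it to miss $w$, and to meet the $\alpha$-curves and $\lambda$-curves in vertical arcs. Define curves $\gamma_i$ as follows.
\begin{itemize}
\item For $i>k$, let $\gamma_i\subset A_i$ be a small translate of $\beta_i$, meeting it twice.
\item For $i\le k$, let $\gamma_i$ agree with $\lambda_i$ outside $A_i$ and spiral $n_i$ times inside $A_i$, so that it represents
\[
a_i=\lambda_i+n_i\mu_i .
\]
We put one turn in the upper half of $A_i$, and the other $n_i-1$ turns in the interior of the lower half $B_i=S^1\times[-1,0]$.
\end{itemize}
Then $(\Sigma,\al,\ga,w)$ is a diagram for $Y_n$. All $k$ spirals have the same handedness, by our assumption on the signs $\mu_i\cdot\lambda_i$.

Call a generator of this diagram \emph{basic} if it has no coordinate in any $B_i$. The basic generators form a finite set $\mathcal X$ which is independent of $n$. Every generator can be written uniquely as $\x^j$, where $\x\in\mathcal X$ and $j=(j_1,\dots,j_k)$ satisfies $0\le j_i<n_i$. Here $\x^j$ is obtained by moving the $\gamma_i$-coordinate of $\x$ down its vertical $\alpha$-arc through $j_i$ turns of the spiral. We require $j_i=0$ if that coordinate lies outside $A_i$.

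The difference between the $\SpinC$ structures of two generators is the class of a cycle that joins them along the $\alpha$-curves and returns along the $\gamma$-curves \cite[Section 2.6]{OSOne}. After reversing both $\mu_i$ and $\lambda_i$ if necessary, we therefore have
\begin{equation}\label{eq:Shift}
\s_w(\x^j)=\s_w(\x)+\sum_i j_i\mu_i .
\end{equation}

Let $\mathcal X^\circ\subset\mathcal X$ consist of the basic generators whose $\gamma_i$-coordinate lies in $A_i$ for every $i$. Vertical projection in the annuli gives a bijection $\x\mapsto\bar\x$ from $\mathcal X^\circ$ to the generators of $(\Sigma,\al,\be)$.

For $\x,\y\in\mathcal X^\circ$, choose a cycle joining them as above, whose arc on $\gamma_i$ stays in the upper half of $A_i$ for each $i\le k$. Pushed into the $\alpha$-handlebody, it defines a class
\[
\epsilon(\x,\y)\in H_1(M;\Z)
\]
which is independent of $n$. The image of this class in $H_1(Y_n;\Z)$ is $\s_w(\y)-\s_w(\x)$. Vertical projection deforms the cycle into one joining $\bar\x$ and $\bar\y$, so the image in $H_1(Z;\Z)$ is $\s_w(\bar\y)-\s_w(\bar\x)$.

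\subsection{Locating the spin structure}

\begin{lemma}\label{lem:Parity}
There are classes $e_\x\in H_1(M;\Z)$, indexed by $\x\in\mathcal X$ and independent of $n$, with the following property. Let $\sigma$ be a spin structure on $Y_n$ with $q_\sigma(\mu_i)=0$ for all $i$. If $\s_w(\x^j)=\s_\sigma$, then
\begin{equation}\label{eq:Parity}
e_\x+2\sum_i j_i\mu_i=\sum_i\rho_ia_i
\end{equation}
in $H_1(M;\Z)$, for some odd integers $\rho_1,\dots,\rho_k$.
\end{lemma}

\begin{proof}
Take a gradient-like vector field for the diagram with $n=(1,\dots,1)$, equal to $\partial_t$ on a collar $\Sigma\times[-1,1]$. The manifold $Y_n$, together with a gradient-like field, is obtained by cutting along $\Sigma\times\{0\}$ and regluing by $n_i-1$ Dehn twists supported in the interior of each $B_i$. We take these twists to rotate the circles of $B_i$, so that they preserve the vector field $\partial_\theta$ tangent to those circles.

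Let $V_i\subset Y_n$ be the solid torus that results from $B_i\times[-\frac12,\frac12]$. Both $\partial_t$ and $\partial_\theta$ are defined on $V_i$. The exterior of the $V_i$, and the gradient-like field on it, are independent of $n$. The core of $V_i$ is parallel to $\beta_i$, which is a longitude of the $i$th filling solid torus of $Y_n$. So this exterior is identified with $M$. Under the identification, the circles of $B_i$ have slope $\mu_i$ and the meridian of $V_i$ is $a_i$.

Let $v$ be a nowhere-zero vector field on $M$ which equals $\partial_t$ along $\partial M$. Write
\[
e(v)\in H^2(M,\partial M;\Z)=H_1(M;\Z)
\]
for the Euler class of $v^\perp$ relative to the section $\partial_\theta$. Two such fields $v_0$ and $v_1$ have a difference class $u\in H^2(M,\partial M;\Z)$, the first obstruction to a homotopy relative to the boundary. It satisfies $e(v_1)-e(v_0)=2u$. If both fields are extended over the $V_i$ by $\partial_t$, then the image of $u$ in $H_1(Y_n;\Z)$ is the difference of their $\SpinC$ structures; see \cite{Turaev}.

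For $\x\in\mathcal X$, the structure $\s_w(\x)$ is represented by a field $v_\x$, obtained by modifying the gradient-like field near the trajectories through $w$ and through the coordinates of $\x$. These trajectories miss the $V_i$, because $\x$ is basic. So $v_\x$ equals $\partial_t$ on the $V_i$, and its restriction to $M$ can be chosen independently of $n$. We set $e_\x=e(v_\x)$.

Now represent $\sigma$ by a framing $(v,v',v'')$. There are two homotopy classes of positive framings over $V_i$, and they are distinguished by $q_\sigma(\mu_i)$. Since $q_\sigma(\mu_i)=0$, we may assume after a homotopy that, on $V_i$, we have $v=\partial_t$ and the angle from $\partial_\theta$ to $v'$ is a map $V_i\to S^1$ of degree one on the core. The restriction of this map to $\partial V_i$ is Poincar\'e dual to the meridian $\pm a_i$. Because $v'$ trivializes $v^\perp$ over all of $M$, it follows that
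\[
e(v)=\sum_i\pm a_i .
\]

Let $u$ be the difference class of $v_\x$ and $v$, so that $2u=\sum\pm a_i-e_\x$. If $\s_w(\x^j)=\s_\sigma$, then $u-\sum j_i\mu_i$ vanishes in $H_1(Y_n;\Z)$, by \eqref{eq:Shift}. It is therefore an integer combination of the $a_i$. Multiplying by two gives \eqref{eq:Parity}.
\end{proof}

Since the $\mu_i$ are independent, there are homomorphisms $f_i\colon H_1(M;\Z)\to\Q$ with $f_i(\mu_l)=\delta_{il}$. Let $C\ge1$ be an upper bound for the finitely many numbers
\[
|f_i(e_\x)|,\qquad |f_i(\epsilon(\x,\y))|,\qquad \sum_l|f_i(\lambda_l)| .
\]
This constant is independent of $n$. We fix an integer $N>6C$, and assume from now on that $n_i\ge N$ for all $i$.

If $(r_1,\dots,r_k)$ is a non-zero integer vector and $|r_i|$ is its largest entry in absolute value, then
\begin{equation}\label{eq:Large}
\Bigl|f_i\Bigl(\sum_l r_la_l\Bigr)\Bigr|\ \ge\ (n_i-C)\,|r_i|\ >\ 5C .
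\end{equation}
In particular, the $a_i$ are linearly independent. Also, a positive multiple $r\mu_1$ can lie in their integer span only if $r\ge\min_i n_i-C$. This proves the last assertion of Theorem~\ref{thm:Surgery}.

Fix a spin structure $\sigma$ as in the theorem, and let $\mathcal G$ be the set of generators of $(\Sigma,\al,\ga,w)$ that represent $\s_\sigma$.

\begin{lemma}\label{lem:Middle}
If $\x^j\in\mathcal G$, then $|j_i-n_i/2|\le C$ for all $i$. In particular, $\x\in\mathcal X^\circ$.
\end{lemma}

\begin{proof}
Let $\rho\geq 1$ be the largest of the $|\rho_i|$ in \eqref{eq:Parity}. Applying $f_i$ to that equation gives
\[
|2j_i-\rho_in_i|\le C+C\rho\le 2C\rho .
\]
For an index with $|\rho_i|=\rho$, we obtain $\rho(n_i-2C)\le 2j_i<2n_i$. Since $n_i>6C$, this gives $\rho<3$. The $\rho_i$ are odd, so they are all $\pm1$. The value $-1$ is excluded by the displayed inequality, because $j_i\ge0$. This proves the estimate. It follows that every $j_i$ is positive, so $\x\in\mathcal X^\circ$.
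\end{proof}

\begin{lemma}\label{lem:Bijection}
If $\mathcal G$ is non-empty, then $\x^j\mapsto\bar\x$ is a bijection from $\mathcal G$ to the set of all generators of $(\Sigma,\al,\be,w)$ in one $\SpinC$ structure $\ft$ on $Z$.
\end{lemma}

\begin{proof}
Fix $\x^j\in\mathcal G$, and put $\ft=\s_w(\bar\x)$. If $\y^l\in\mathcal G$, then by \eqref{eq:Shift} the class
\[
\epsilon(\x,\y)+\sum_i(l_i-j_i)\mu_i
\]
is an integer combination of the $a_i$. By Lemma~\ref{lem:Middle}, each $f_i$ has absolute value at most $3C$ on this class. So the class is zero, by \eqref{eq:Large}. It follows that $\epsilon(\x,\y)$ vanishes in $H_1(Z;\Z)$, so that $\s_w(\bar\y)=\ft$. It also follows that $l$ is determined by $\y$. This proves injectivity.

Conversely, suppose that $\y\in\mathcal X^\circ$ and $\s_w(\bar\y)=\ft$. Then $\epsilon(\x,\y)=\sum\kappa_i\mu_i$ for some integers $\kappa_i$, and applying $f_i$ shows that $|\kappa_i|\le C$. Set $l_i=j_i-\kappa_i$. Then $|l_i-n_i/2|\le2C$, so $0<l_i<n_i$ and the generator $\y^l$ is defined. It belongs to $\mathcal G$ by \eqref{eq:Shift}.
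\end{proof}

\subsection{The chain map}

Consider the boundary of a periodic domain of either diagram. The $\alpha$-curves, and the curves $\beta_i$ and $\gamma_i$ with $i>k$, are null-homologous in $M$. The $\mu_i$ are independent in $H_1(M;\Q)$, and so are the $a_i$. So the boundary involves no $\beta_i$ or $\gamma_i$ with $i\le k$. The two diagrams therefore have the same periodic domains, apart from the small isotopies from $\beta_i$ to $\gamma_i$ for $i>k$. It follows that $(\Sigma,\al,\ga,w)$ is admissible, and we obtain an identification
\[
H_2(Y_n;\Z)\cong H_2(Z;\Z).
\]
Let $S$ be the class of the non-separating sphere, regarded as a non-zero element of either group. We use the same letter $\omega$ for corresponding real cohomology classes on $Y_n$ and $Z$.

If $\mathcal G$ is empty, then $\s_\sigma$ is certainly negligible. Otherwise, Theorem~\ref{thm:Surgery} follows from Lemma~\ref{lem:Sphere} and the next proposition.

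\begin{prop}
If $\mathcal G$ is non-empty and $\ft$ is as in Lemma~\ref{lem:Bijection}, then for every $\omega$,
\[
\HF(Y_n,\s_\sigma;\omega)\cong\HF(Z,\ft;\omega).
\]
\end{prop}

\begin{proof}
Choose an area form $\Omega$ representing $\omega$ for the diagram $(\Sigma,\al,\be,w)$. Let $\delta>0$ be smaller than the area of each component of the complement of the $\alpha$-, $\beta$- and $\lambda$-curves. Nothing so far has depended on the widths of the annuli. So, with $n$ and $\Omega$ fixed, we may make $A=\bigcup A_i$ thin enough that:
\begin{enumerate}
\item every region of $(\Sigma,\al,\be,\ga)$ not contained in $A$ has area greater than $\delta$;
\item $(\max_i n_i)\int_A\Omega<\delta$.
\end{enumerate}
For $i>k$, we also arrange that the two bigons between $\beta_i$ and $\gamma_i$ have equal area. Then $\Omega$ represents $\omega$ for $(\Sigma,\al,\ga,w)$ as well.

For $i\le k$, the curves $\gamma_i$ and $\beta_i$ meet once. In the universal cover of $A_i$, lifts of these two curves bound a triangle with each lift of an $\alpha$-arc. The cyclic order of the sides of these triangles depends only on the handedness of the spirals. We suppose it is the order appropriate to the triple $(\al,\ga,\be)$. In the other case one uses the triple $(\al,\be,\ga)$, and the same argument gives an isomorphism in the opposite direction.

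The diagram $(\Sigma,\ga,\be,w)$ is the standard one for $\#^{h-k}(S^1\times S^2)$. Its top generator $\Theta$ is a cycle in the area-weighted complex, because the bigons in each pair have equal area. For a generator $\mathbf u$ in $\mathcal G$, define
\[
\Phi(\mathbf u)=\sum_{\s_w(\mathbf z)=\ft}\ \sum_{\psi}\#\mathcal M(\psi)\,T^{\int_\psi\Omega}\,\mathbf z .
\]
The inner sum is over the classes of triangles $\psi\in\pi_2(\mathbf u,\Theta,\mathbf z)$ with Maslov index zero and $n_w(\psi)=0$. Only classes with non-negative domains contribute, and only finitely many of these have area below a given bound. So the sum converges in $\Lambda$. Since area is additive, the usual count of the ends of one-dimensional moduli spaces \cite[Section 8]{OSOne} shows that $\Phi$ is a chain map.

For each $\x^j\in\mathcal G$, there is a \emph{small triangle} in $\pi_2(\x^j,\Theta,\bar\x)$. Its domain consists of one piece in each $A_i$, which is the projection of an embedded triangle in the universal cover. As in \cite[Section 4]{OSKnots}, this class has index zero and contributes $1$, by the Riemann mapping theorem. Its multiplicities are at most $\max n_i$, so its area is less than $\delta$.

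We claim that this is the only class starting at $\x^j$ whose domain is non-negative and supported in $A$. In any such domain, the $\alpha$-boundary in $A_i$ lies in the vertical arcs, so its two endpoints lie on the same arc. The output is therefore $\bar\x$. The difference from the small triangle is then, in each $A_i$, a chain bounded by complete curves of the diagram. For $i\le k$ this chain is zero, since the only complete curve in $A_i$ is the core $\beta_i$. For $i>k$ it is a multiple of the difference of the two bigons, and any non-zero multiple would create a negative multiplicity. This proves the claim.

Every other contributing class covers a region not contained in $A$, and so has area greater than $\delta$. By Lemma~\ref{lem:Bijection}, the map $\Phi$ is given by a square matrix, with the small triangles on the diagonal. After we divide each column by the weight of its small triangle, the matrix is the identity plus terms with positive exponents. Its determinant is therefore non-zero, and $\Phi$ is an isomorphism of complexes.
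\end{proof}

\section{Further applications}
\label{sec:Further}

Put $D=2d$. By Lemma~\ref{lem:Anosov}, Theorem~\ref{thm:Covers} will follow if each of its two classes contains infinitely many $D$-obstructed hyperbolic manifolds.

\subsection{Covers of fibered manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:Covers}\,(1)]
Let $p>D$ be prime; in particular, $p$ is odd. Take a graph in $\R^3$ with two vertices on an axis, joined by $p$ edges which are permuted cyclically by the rotation through $2\pi/p$. Let $F$ be the boundary of an invariant regular neighborhood. It has genus $p-1$. Let $c_1,\dots,c_{p-1}$ be meridians of all but one of the edges, and let $\phi_0$ be the rotation of $F$. It extends over the neighborhood, so it preserves $L$. By Lemma~\ref{lem:Coset} and Proposition~\ref{prop:Twist}, it suffices to check that $\phi_0$ is $D$-suitable.

The rotation has four fixed points on $F$, and the quotient is a sphere. Hence
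\begin{equation}\label{eq:Norm}
1+\phi_0+\dots+\phi_0^{p-1}=0\quad\text{on }H_1(F;\Z).
\end{equation}
The manifold $Y(\phi_0)$ is Seifert fibered over the sphere, with four singular fibers of multiplicity $p$. So its fundamental group is generated by a central element $z$ and four elements whose $p$th powers are powers of $z$. Any image of this group in $S_D$ has order prime to $p$. It is therefore generated by the image of $z$, and is abelian. By \eqref{eq:Norm}, the image of $H_1(F;\Z)$ in $H_1(Y(\phi_0);\Z)$ is killed by $p$. So every homomorphism to $S_D$ is trivial on $\pi_1(F)$. This is condition (1) of Definition~\ref{def:Suitable}.

If $1\le m\le D$, then $\phi_0^m$ generates the same group as $\phi_0$. A class $x\in H_1(F;\F)$ fixed by $\phi_0^m$ is thus fixed by $\phi_0$, and \eqref{eq:Norm} gives $x=px=0$. This is condition (2).

The spin structure of $\R^3$ induces an invariant quadratic form on $F$. It vanishes on the $c_i$, because they bound compressing disks. This is condition (3).
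\end{proof}

\subsection{Arbitrary first Betti number}

\begin{proof}[Proof of Theorem~\ref{thm:Covers}\,(2)]
Let $Z_0=\#^b(S^1\times S^2)$ if $b\ge1$, and let $Z_0=\mathbb{RP}^3\#\mathbb{RP}^3$ if $b=0$. In the second case $Z_0$ is doubly covered by $S^1\times S^2$. So in both cases, each finite cover of $Z_0$ has a further finite cover containing a non-separating sphere.

By a theorem of Myers \cite{Myers}, there is a null-homotopic knot $K\subset Z_0$ with hyperbolic complement. Let $\mu$ and $\lambda$ be its meridian and Seifert longitude. Put $r=D!$, which is even, and let $X_n$ be the result of surgery on $K$ along
\[
r\lambda+(rn+1)\mu .
\]
Then $H_1(X_n;\Z)\cong H_1(Z_0;\Z)\oplus\Z/(rn+1)\Z$. So for $n>0$ these manifolds are distinct, and they have first Betti number $b$. They are hyperbolic for large $n$ \cite{Thurston}.

Since $K$ is null-homotopic, the quotient of $\pi_1(X_n)$ by the normal closure of $\mu$ is $\pi_1(Z_0)$. Each finite cover $Z'$ of $Z_0$ therefore induces a cover $X_n'$ of $X_n$. The preimage of $K$ in $Z'$ consists of null-homotopic knots $K_1,\dots,K_k$, each mapping homeomorphically to $K$. The manifold $X_n'$ is obtained by surgery on every $K_i$, with coefficient $n+1/r$ in the lifted framing.

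Every element of $S_D$ has order dividing $r$. The relation $\lambda^r\mu^{rn+1}=1$ thus shows that every homomorphism $\pi_1(X_n)\to S_D$ kills $\mu$. So all covers of $X_n$ of degree at most $D$ are induced from covers $Z'$ in a finite list, which is independent of $n$. Taut foliations with zero Euler class pull back to covers. It is therefore enough to fix a finite cover $Z'$ containing a non-separating sphere, and to show that $X_n'$ has no such foliation for large $n$.

We convert to integral surgeries, as in \cite{OSRational}. Surgery with coefficient $n+1/r$ on $K_i$ is equivalent to surgery with coefficient $n$ on $K_i$, together with surgery with coefficient $-r$ on a small meridional circle of $K_i$. Let $M$ be obtained from the exterior of the $K_i$ by performing the surgeries on these circles. In the notation of Theorem~\ref{thm:Surgery}, we have $X_n'=Y_{(n,\dots,n)}$, and $Z$ is the connected sum of $Z'$ with $k$ lens spaces. So $Z$ contains a non-separating sphere, and the $K_i$ are rationally null-homologous in $Z$. The hypotheses of that theorem hold.

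Let $T_i$ be the boundary of a tubular neighborhood of $K_i$ which also contains the meridional circle. In $X_n'$ it bounds a solid torus with meridian $r\lambda_i+(rn+1)\mu_i$. This class equals $\mu_i$ in $H_1(T_i;\F)$, because $r$ is even. So every spin structure $\sigma$ on $X_n'$ has $q_\sigma(\mu_i)=0$ on $T_i$. The copies of $\mu_i$ on $T_i$ and on $\partial M$ are isotopic as framed curves, across an annulus missing the meridional circle. Corollary~\ref{cor:Surgery} now completes the proof.
\end{proof}

\subsection{Partially hyperbolic diffeomorphisms}

Fenley and Potrie proved that a closed hyperbolic three-manifold which admits a partially hyperbolic diffeomorphism also admits an Anosov flow \cite{FP}. Combining this with our results, we obtain:

\begin{cor}
The manifolds of Theorem~\ref{thm:Main} admit no partially hyperbolic diffeomorphism. The same holds for all covers of degree at most $d$ of the manifolds of Theorem~\ref{thm:Covers}. \qed
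\end{cor}

\end{document}
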